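# Sparse random graphs converge locally-globally: free energy limits without convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the free energy of every finite spin system on a sparse Erdős–Rényi hypergraph converges, with no convexity or sign condition on the interaction. The same holds for every local Hamiltonian on random graphs with prescribed degrees and on inhomogeneous random graphs. It follows that random regular graphs converge in the local-global sense, answering a question of Hatami, Lovász and Szegedy, and that their minimum bisection has a scaling limit. We also obtain the Bollobás–Riordan conjecture on the partition metric, and Gamarnik's right-convergence conjecture for all models with a soft state.

## 1. Introduction

### 1.1 Previous results

Does an optimum or a log-partition function on a sparse random graph, divided by the number of vertices, have a limit? The main tool for this question has been the interpolation method of Guerra and Toninelli [10]. Franz and Leone [8] adapted it to sparse models, and Bayati, Gamarnik and Tetali [3] used it for independent sets, maximum cuts and other problems. Its general forms are due to Gamarnik [9] for Erdős–Rényi hypergraphs and to Salez [22] for prescribed degrees. Huang [13] extended it to the maximum bisection. All these results need a convexity property of the interaction.

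In 2026 the Mézard–Parisi formula was proved for diluted models that admit an interpolation bound [19, 20]. For general interactions, [20] gives a lower bound. For fully connected Gaussian models, convexity has been removed; see Chen, Issa and Mourrat [5] and Ho [12].

To my knowledge, the following problems have remained open.

- Hatami, Lovász and Szegedy [11] asked whether random regular graphs converge in the local-global sense. Convergence was known along subsequences; see [2].
- Bollobás and Riordan [4, Conjecture 5.3] conjectured that sparse random graphs with a bounded kernel are Cauchy in the partition metric.
- Gamarnik [9, Conjecture 1] conjectured that sparse Erdős–Rényi hypergraphs are right-convergent.
- The minimum bisection was not known to have a scaling limit. Large-degree asymptotics are in [7], and bounds for cubic graphs are in [16].

### 1.2 Results

Fix $K\ge2$, $c>0$, a finite spin set $S$, and finite sets $T,T'$ of vertex and edge marks, each carrying a probability law of full support. An *edge* on $[N]$ is a tuple $e=(v_1,\dots,v_K,\ell)\in[N]^K\times T'$. Let $\lambda$ be the law of an edge with independent uniform vertices and an independent mark. The random hypergraph $\mathbb G_N$ has i.i.d. vertex marks $t_v$ and $\lfloor cN\rfloor$ independent edges of law $\lambda$.

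For $\tau\in A^N$, write $\tau(e)=(\tau_{v_1},\dots,\tau_{v_K},\ell)$, and let $\pi(\tau)$ be the empirical distribution of $\tau$. For a spin configuration $\sigma$, put $\hat\sigma_v=(t_v,\sigma_v)$. Let $\psi:(T\times S)^K\times T'\to\mathbb R$ be arbitrary, and let $g$ be a continuous function on the probability measures on $T\times S$. For a marked hypergraph $G=(V,E)$ set
$$
\mathcal H_G(\sigma)=\sum_{e\in E}\psi(\hat\sigma(e))+|V|\,g(\pi(\hat\sigma)),\qquad F(G)=\log\sum_{\sigma\in S^V}e^{\mathcal H_G(\sigma)}.
$$

**Theorem 1.** *$F(\mathbb G_N)/N$ converges almost surely and in $L^1$ to a constant.*

Almost sure statements in this paper hold under any coupling of the different sizes. Now let $G_n$ be one of the following graphs on $[n]$.

- **(a)** The configuration model with degrees $d_n(1),\dots,d_n(n)$. Their empirical law converges to some $\mu$, and their average converges to the mean $\bar\mu<\infty$. This is the setting of [22].
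- **(b)** The uniform simple graph with such degrees, when also $\bar\mu>0$, the degree sum is even, and $\sum_i d_n(i)^2=O(n)$. This includes random $d$-regular graphs.
- **(c)** The graph with i.i.d. uniform types $x_v\in[0,1]$ and independent edges of probabilities $\min(1,\kappa(x_v,x_{v'})/n)$, where $\kappa\ge0$ is bounded, symmetric and measurable. This includes $G(n,c/n)$.

For $\sigma\in S^n$, let $\mu^r_{G,\sigma}$ be the law of the rooted, $\sigma$-coloured ball of radius $r$ around a uniform vertex of $G$, up to isomorphism. Laws on balls are compared in total variation.

**Theorem 2.** *For every finite $S$, every $r$ and every bounded Lipschitz function $U$,*
$$
\frac1n\log\sum_{\sigma\in S^n}\exp\big(nU(\mu^r_{G_n,\sigma})\big)
$$
*converges almost surely to a constant. The constant depends on the graph model only through $\mu$ or $\kappa$.*

**Corollary 3.** *For the same graphs, the following converge almost surely to deterministic limits.*

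1. *(Local-global convergence.) The set $\{\mu^r_{G_n,\sigma}:\sigma\in S^n\}$, in Hausdorff distance, for all $r$ and $S$.*
2. *(Partition convergence.) The set of matrices $(e(V_i,V_j)/n)_{i,j\le q}$ of edge counts over all partitions into $q$ parts whose sizes differ by at most one, in Hausdorff distance. In particular, the minimum bisection divided by $n$ converges.*
3. *(Right convergence.) The quantity $\frac1n\log\sum_\sigma\prod_vh(\sigma_v)\prod_{vv'\in E}J(\sigma_v,\sigma_{v'})$, for every $h>0$ and every symmetric matrix $J\ge0$ with at least one strictly positive row.*

The next statement is the main theorem of [9] with its convexity hypothesis deleted. Let $\Omega_0\subset\Omega\subset\mathbb R$ be measurable, with $\Omega_0$ of finite measure, and let $0<\rho<1$. Give the vertices and edges of $\mathbb G_N$ i.i.d. random potentials $h_v:\Omega\to[0,\infty)$ and $J_e:\Omega^K\to[0,1/\rho]$. The *soft state* assumption of [9] is that $\rho\le\int_{\Omega_0}h_v\le\int h_v\le1/\rho$, and that $J_e\ge\rho$ whenever one of its arguments lies in $\Omega_0$.

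**Corollary 4.** *Under this assumption, $\frac1N\log\int\prod_vh_v(x_v)\prod_eJ_e(x_e)\,dx$ converges in $L^1$ to a constant.*

We do not identify the limits, and we do not treat partition functions with hard constraints and no soft state. Salez [22] asked whether every additive Lipschitz graph parameter has a limit. Section 7 shows that the literal answer is no, so some restriction such as the locality in Theorem 2 is needed.

### 1.3 Idea of the proof

Let $1\ll n\ll N$. Sample $\sigma$ from the Gibbs measure on $\mathbb G_N$, and only afterwards split the vertices at random into blocks of size about $n$. Keeping $\sigma$ fixed, we delete the edges in small batches and plant new ones inside the blocks, with the same statistics. The new graph carries a good configuration by construction. The task is to keep its law close, in relative entropy, to that of independent unplanted blocks.

Deleting an edge lowers this relative entropy by the amount that an observer of the graph could predict about the edge. We choose the planting rule so that a new edge is no more predictable than a deleted one. For this, the observer's posterior must look statistically the same in all blocks. It does: given all other randomness, the blocks are symmetric and drawn from a product measure, and after random pinning the posterior depends continuously on them. This symmetry replaces convexity.

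We borrow quiet planting [1, 15], pinning [6, 18, 21], Marton's transportation inequality [17], and the entropy-increment proof of regularity lemmas [23]. Ho [12] also compares a system with many blocks through symmetry and concentration, using Gaussian log-concavity.

We write $H$, $I$ and $\mathrm{KL}$ for entropy, mutual information and relative entropy. We write $d_H$ for Hamming distance and $\nu[f]$ for $\int f\,d\nu$.

## 2. Random blocks and stable colourings

In Sections 2–4, $N$ and $k$ tend to infinity with $N/k\to\infty$. All alphabets, and two constants $\Lambda>1$ and $0<\varepsilon<1$, are fixed in this limit. Put $p=\lfloor\varepsilon N\rfloor$.

Let $b=(b_v)_{v\in[N]}$ be i.i.d. uniform labels in $[k]$. *Block* $a$ is $\{v:b_v=a\}$, and $N_a$ is its size. All other randomness in the construction is collected in a variable $Z$ independent of $b$. A *fresh* variable is a component of $Z$ independent of everything introduced before it. A *colouring* is a function $\tau=\tau(Z,b)\in A^N$, with $A$ finite, that is unchanged when the labels $1,\dots,k$ are permuted.

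An edge is *internal* if its vertices lie in one block. Let $e\sim\lambda$ be fresh. Let $\theta$ be the probability that $e$ is internal, and let $\mathbb E^{\rm int}$ denote expectation conditional on this event. The variable $Y=kN_1/N$ tends to $1$ in every $L^s$, $s<\infty$, and $\theta=k^{1-K}\mathbb EY^K\ge k^{1-K}$. Hence
$$
\mathbb E\sum_a\big|\theta^{-1}(N_a/N)^K-N_a/N\big|=\mathbb E\big|Y^K/\mathbb EY^K-Y\big|=o(1).\tag{1}
$$
So, up to $o(1)$ in total variation, conditioning on $e$ being internal is the same as leaving $(Z,b)$ unchanged, choosing block $a$ with probability $N_a/N$, and drawing the vertices of $e$ independently from it.

Let $b^0,b^1$ be independent copies of $b$, independent of $Z$, and put $W=(Z,b^0,b^1)$. For $\beta\in\{0,1\}^N$ define $b^\beta_v=b_v^{\beta_v}$. A random pair $(\beta,\beta')$ is *admissible* if

- each of $\beta,\beta'$, taken separately, is uniform and independent of $W$, and
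- $\mathbb E\,d_H(\beta,\beta')=o(N)$.

The coupling between $\beta$ and $\beta'$ may depend on $W$ arbitrarily. A colouring is **stable** if, for every admissible pair,
$$
\mathbb E\,d_H\big(\tau(Z,b^\beta),\tau(Z,b^{\beta'})\big)=o(N).
$$
A colouring that does not depend on $b$ is stable.

**Lemma 5 (equidistribution).** *Let $\tau$ be stable, and let $\pi_a$ be its empirical distribution on block $a$. Then*
$$
\mathbb E\sum_aN_a\|\pi_a-\pi(\tau)\|_1=o(N).
$$
*Consequently $\mathbb E^{\rm int}f(\tau(e))=\mathbb Ef(\tau(e))+o(1)$, uniformly over functions $f$ with $|f|\le1$.*

*Proof.* Let $\mathbf n(Z,b)=(N_a\pi_a)_{a\le k}$ be the array of colour counts, and write $\mathbf n_\beta=\mathbf n(Z,b^\beta)$. The array takes at most $\binom{N+k|A|}{k|A|}=e^{o(N)}$ values.

Marton's inequality [17] states that any law $\nu$ on $\{0,1\}^N$ can be coupled to the uniform law with expected Hamming distance at most $\sqrt{N\,\mathrm{KL}(\nu\|\mathrm{unif})/2}$. Take $\beta$ uniform and independent of $W$, and apply this to the law of $\beta$ given $(W,\mathbf n_\beta)$. We obtain a uniform $\beta'$, independent of $(W,\mathbf n_\beta)$, with
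$$
\mathbb E\,d_H(\beta,\beta')\le\sqrt{N\,H(\mathbf n_\beta\mid W)/2}=o(N).
$$
The pair is admissible, so $\mathbb E\|\mathbf n_\beta-\mathbf n_{\beta'}\|_1=o(N)$. Conditioning on $(W,\mathbf n_\beta)$ and using Jensen's inequality gives
$$
\mathbb E\big\|\mathbf n_\beta-\mathbb E[\mathbf n_\beta\mid W]\big\|_1=o(N).
$$

The same bound, with the same centre, holds for the complementary vector $\mathbf 1-\beta$. Given $Z$, the labellings $b^\beta$ and $b^{\mathbf 1-\beta}$ are independent copies of $b$. Therefore $\mathbb E\|\mathbf n-\mathbb E[\mathbf n\mid Z]\|_1=o(N)$.

By invariance under permuting labels, $\mathbb E[N_a\pi_a\mid Z]=(N/k)\bar\pi$ for all $a$, where $\bar\pi=\mathbb E[\pi(\tau)\mid Z]$. Since $\mathbb E\sum_a|N_a-N/k|=o(N)$, we get $\mathbb E\sum_aN_a\|\pi_a-\bar\pi\|_1=o(N)$. By convexity, $\mathbb E\|\pi(\tau)-\bar\pi\|_1=o(1)$ as well. This proves the first claim, and the second follows from (1). ∎

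A *pinning* of $\tau$ is a list $(J,v_1,\dots,v_J,\tau_{v_1},\dots,\tau_{v_J})$. Here $J$ is fresh and uniform on $\{0,\dots,p-1\}$, and the $v_i$ are fresh uniform vertices.

**Lemma 6 (pinning).** *Let $\mathcal O$ consist of a discrete variable $\mathcal O^-$ and a subsequent pinning of $\tau$. Let $X$ be any discrete variable, possibly depending on the pinning, with $I(\tau;X\mid\mathcal O)=o(N)$. Then $\sum_vI(\tau_v;X\mid\mathcal O)=o(N)$.*

*Proof.* Let $h_j$ be the entropy of the colour of a uniform vertex, given that vertex, $\mathcal O^-$ and $j$ pins. The $h_j$ are nonincreasing and lie in $[0,\log|A|]$. Let $\mathbf x$ be a list of $l$ further uniform vertices, independent of everything, including $X$. Subadditivity and the chain rule give
$$
\frac lN\sum_vH(\tau_v\mid\mathcal O,X)\ge H(\tau_{\mathbf x}\mid\mathbf x,\mathcal O)-I(\tau;X\mid\mathcal O)\ge l\,\mathbb Eh_{J+l}-I(\tau;X\mid\mathcal O).
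$$
Also $\frac1N\sum_vH(\tau_v\mid\mathcal O)=\mathbb Eh_J$, and telescoping gives $\mathbb E(h_J-h_{J+l})\le(l/p)\log|A|$. Thus
$$
\frac1N\sum_vI(\tau_v;X\mid\mathcal O)\le\frac lp\log|A|+\frac{I(\tau;X\mid\mathcal O)}l .
$$
Take $l=\lceil\alpha N\rceil$, let $N\to\infty$, and then let $\alpha\to0$. ∎

New edges are planted in batches. Let $\tau$ be a colouring and $w:A^K\times T'\to[0,\Lambda]$ a deterministic function. A **batch driven by $(\tau,w)$** is a list $(\tilde e_l,\omega_l)_{l\le P}$, where $P=\lfloor\Lambda p/\theta\rfloor$. The *candidates* $\tilde e_l$ are fresh edges of law $\lambda$. The bit $\omega_l$ equals $1$ if and only if $\tilde e_l$ is internal and a fresh uniform variable on $[0,1]$ is at most $w(\tau(\tilde e_l))/\Lambda$. In that case $\tilde e_l$ is *accepted*. The uniform variables are not part of the batch. A *null batch* is one with $w\equiv1$.

**Lemma 7 (posteriors).** *Let $\tau$ be stable. Let $\mathcal O$ consist of a finite-valued function of $Z$, the labels $b$, a bounded number of batches driven by stable colourings, and finally a pinning of $\tau$. Put $\eta_v=\mathrm{Law}(\tau_v\mid\mathcal O)$. For a fixed integer $M$ and a fresh uniform $\xi\in[0,1)$, put $\hat\eta_v(x)=\lfloor M\eta_v(x)+\xi\rfloor/M$. Then:*

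1. *$(\tau_v,\hat\eta_v)_{v\in[N]}$ is a stable colouring.*
2. *For $e=(v_1,\dots,v_K,\ell)$, we have $\mathbb E^{\rm int}\big\|\mathrm{Law}(\tau_{v_1},\dots,\tau_{v_K}\mid\mathcal O,e)-\bigotimes_s\eta_{v_s}\big\|_1=o(1)$.*

*Proof.* (1) Permuting the labels preserves the law of $(Z,b)$ and changes neither $\tau$ nor any component of $\mathcal O$ other than $b$. So it does not change $\eta$, and $(\tau,\hat\eta)$ is a colouring.

Fix an admissible pair. Unprimed objects are evaluated at $b^\beta$ and primed ones at $b^{\beta'}$. Call a candidate *possible* if some label belongs to $\{b^0_v,b^1_v\}$ for all its vertices $v$. Put $R_a=\#\{v:a\in\{b_v^0,b_v^1\}\}$.

We have $P=O(Nk^{K-1})$. Given $(b^0,b^1)$, the number of possible candidates containing $v$ is therefore binomial with mean
$$
O\Big(\sum_{a\in\{b^0_v,b^1_v\}}(kR_a/N)^{K-1}\Big).
$$
So this number has bounded second moment. In particular there are $O(N)$ possible candidates in expectation. By Cauchy–Schwarz, any random vertex set of expected size $o(N)$ meets $o(N)$ of them in expectation. A bit can differ between the two copies only if its candidate is possible and contains a vertex whose label or driving colour differs. Hence $o(N)$ bits differ in expectation.

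For a random subset $C$ of a random finite set $C_0$ and any $\alpha\in(0,1)$, comparison with the weights $\alpha^{|C|}(1+\alpha)^{-|C_0|}$ gives
$$
H(C\mid C_0)\le\alpha\,\mathbb E|C_0|+\log(1/\alpha)\,\mathbb E|C|.
$$
Given $(\mathcal O,b^0,b^1)$, we can specify $\mathcal O'$ by listing the vertices whose label changes, the bits that change, and the changes in $\tau$. It follows that $H(\mathcal O'\mid\mathcal O,b^0,b^1)=o(N)$.

Given $b^\beta$, the pair $(b^0,b^1)$ is independent of $Z$, so $I(\tau;b^0,b^1\mid\mathcal O)=0$. Thus $I(\tau;\mathcal O'\mid\mathcal O)=o(N)$. Lemma 6 and Pinsker's inequality give
$$
\mathbb E\sum_v\|\eta_v-\mathrm{Law}(\tau_v\mid\mathcal O,\mathcal O')\|_1=o(N).
$$
The same holds with the two copies exchanged. Since $\mathbb E\,d_H(\tau,\tau')=o(N)$, we conclude that $\mathbb E\sum_v\|\eta_v-\eta_v'\|_1=o(N)$.

If $\|\eta_v-\eta'_v\|_1\le\alpha$ but $\hat\eta_v\ne\hat\eta_v'$, then some $M\eta_v(x)+\xi$ is within $M\alpha$ of an integer. This has probability at most $2|A|M\alpha$, because $\xi$ is independent of $\eta_v$. Letting $\alpha\to0$ proves stability.

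(2) Choose $K-1$ independent uniform vertices in each nonempty block. Let $X$ record these vertices and their colours. Then $I(\tau;X\mid\mathcal O)\le kK\log|A|=o(N)$, so Lemma 6 applies.

Let $v$ be a uniform vertex. The first $s-1$ chosen vertices in its block, followed by $v$, have the law of $v_1,\dots,v_s$ in the sampling described after (1). Under that sampling, therefore,
$$
I(\tau_{v_s};\tau_{v_1},\dots,\tau_{v_{s-1}}\mid\mathcal O,e)=o(1).
$$
The sum over $s$ is the expected relative entropy of the joint law with respect to the product of its marginals. Pinsker's inequality and (1) finish the proof. ∎

## 3. Moving edges into the blocks

Let $\sigma$ be sampled from the Gibbs measure of $\mathbb G_N$. Both $\mathbb G_N$ and $\sigma$ are part of $Z$.

### 3.1 Constants

Fix $0<\delta<\min(1/2,c/3)$ and set
$$
\Gamma=e^{1+\delta^{-3}},\qquad\Lambda=1+\Gamma^2/\delta,\qquad i_*=\lceil\delta^{-9}\rceil,\qquad\gamma=\delta^3(\delta/c)^{i_*}.
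$$
Let $A_0=T\times S$. Given $A_i$, choose an integer $M_i$ with $(1+|A_i|/M_i)^K\le1+\delta/\Gamma$, and let $A_{i+1}=A_i\times\{0,1/M_i,\dots,1\}^{A_i}$. Finally put
$$
\varepsilon=\frac{\delta\gamma}{\Lambda+\log|A_{i_*}|},\qquad u=\lfloor\delta N\rfloor,\qquad q=\lfloor\gamma N\rfloor,\qquad p=\lfloor\varepsilon N\rfloor.
$$
The construction makes a bounded number of choices, each among boundedly many options. We pass to subsequences so that these choices do not depend on $N$.

### 3.2 States and potentials

A **state** $(L,e_1,\dots,e_m)$, with $2u\le m\le cN$, has the following properties.

- $L=(t,b,B_1,\dots,B_s)$, where $s$ is bounded and the $B_j$ are batches driven by stable colourings.
- The edges $e_j$ are functions of $Z$, and they are exchangeable given $(\sigma,L)$.
- $(\hat\sigma,e_1)$ has the same law as when $e_1$ is the first edge of $\mathbb G_N$.

In particular, $\bar\psi=\mathbb E\psi(\hat\sigma(e_1))$ is the same for all states.

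We assign *reference laws* as follows. Edges are independent with law $\lambda$. A batch is a null batch, given $b$. The reference law $\mathbb P_0$ of $L$ gives $(t,b)$ its true law and makes the batches conditionally independent null batches. Write
$$
\mathsf D(X\mid X')=\mathbb E\,\mathrm{KL}\big(\mathrm{Law}(X\mid X')\,\big\|\,\text{reference law of }X\big),
$$
where $X'$ includes $b$ whenever $X$ is a batch. This quantity obeys the chain rule, and
$$
\mathsf D(X\mid X',X'')=\mathsf D(X\mid X')+I(X;X''\mid X').\tag{2}
$$
Define
$$
D_j=\mathsf D(L,e_{\le j}),\qquad D_j^*=\mathsf D(L,e_{\le j}\mid\sigma),
$$
and their increments
$$
\Delta_j=D_{j+1}-D_j=\mathsf D(e_{j+1}\mid L,e_{\le j}),\qquad\Delta_j^*=D^*_{j+1}-D^*_j.
$$
By (2) and exchangeability, $0\le\Delta_j\le\Delta_j^*$, and both sequences are nondecreasing. With the window $\mathcal J(m)=\{m-2u,\dots,m-u-1\}$, the two potentials of the state are
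$$
\Phi=\frac1u\sum_{j\in\mathcal J(m)}D_j,\qquad\Psi=D_m^*.
$$
The first bounds the divergence of $L$ from its reference law. The second bounds the information that $L$ carries about $\sigma$.

**Proposition 8 (replacement).** *Suppose $m'=m-p\ge2u$ and $\Delta^*_{m'}\le1/\delta$. For large $N$ there is a state $((L,B),e'_1,\dots,e'_{m'})$ such that*
$$
\Phi'\le\Phi+12\delta p,\qquad\Psi'\le\Psi+2\delta p,\qquad\mathbb E\sum_{e\text{ accepted in }B}\psi(\hat\sigma(e))\ge p\big(\bar\psi-\delta\|\psi\|_\infty\big).
$$

### 3.3 Proof of Proposition 8

Throughout, $e$ denotes a fresh edge of law $\lambda$, and $\varphi(y)=y\log y-y+1$. For $0\le y\le\Gamma$, the inequality $\log x\le x-1$ gives
$$
\Lambda\,\mathrm{KL}\big(\mathrm{Ber}(y/\Lambda)\,\|\,\mathrm{Ber}(1/\Lambda)\big)\le\varphi(y)+\frac{(1-y)^2}{\Lambda-1}\le\varphi(y)+\delta.\tag{3}
$$

**Step 1: a sequence of trial batches.** We build stable colourings $\tau^i\in A_i^N$ for $0\le i\le i_*$, starting with $\tau^0=\hat\sigma$.

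Given $\tau^i$, let $\nu_i$ be the law of $\tau^i(e_m)$ and $\lambda_i$ the law of $\tau^i(e)$. Both are deterministic laws on $A_i^K\times T'$, and $\nu_i\ll\lambda_i$. Put $w_i=d\nu_i/d\lambda_i$, with value $0$ off the support of $\lambda_i$, and put $\bar w_i=\min(w_i,\Gamma)$. For $i<i_*$, proceed as follows.

- Let $B^i$ be a batch driven by $(\tau^i,\bar w_i)$.
- Let $Q_i\subset[m']$ be a fresh uniform subset whose size is uniform on $\mathcal J(m')$.
- Let $\mathcal O_i$ consist of $L$, $B^i$, $Q_0,\dots,Q_i$, the edges $e_{Q_i}=(e_j)_{j\in Q_i}$, and a pinning of $\tau^i$.
- Let $\eta^i_v=\mathrm{Law}(\tau_v^i\mid\mathcal O_i)$, and put $\tau^{i+1}=(\tau^i,\hat\eta^i)$, rounded with $M=M_i$.

Lemma 7 shows that $\tau^{i+1}$ is stable. By induction:

> $(\ast)$ $\mathcal O_i$ and $\tau^{i+1}$ are functions of $\sigma$, $L$, the sets $Q_0,\dots,Q_i$, the edges indexed by their union, and other fresh randomness.

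**Step 2: choosing the batch.** Let $\mathcal E_i=\mathrm{KL}(\nu_i\|\lambda_i)=\lambda_i[\varphi(w_i)]$. By $(\ast)$ and data processing,
$$
\mathcal E_i\le\mathsf D(e_m\mid\sigma,L,e_{\le m'})=\Delta_{m'}^*\le1/\delta.\tag{4}
$$
Since $\tau^{i+1}$ refines $\tau^i$, we have $\mathcal E_{i+1}-\mathcal E_i=\mathrm{KL}(\nu_{i+1}\|w_i\lambda_{i+1})$. For some $i<i_*$ this increment is at most $\delta^8$. Fix that $i$. Pinsker's inequality, and the bound $\varphi(y)\ge\delta^{-3}y$ for $y\ge\Gamma$, give
$$
\|\nu_{i+1}-w_i\lambda_{i+1}\|_1\le\sqrt2\,\delta^4,\qquad\lambda_i[w_i-\bar w_i]\le\delta^2.\tag{5}
$$
Take $B=B^i$, and let $e'_1,\dots,e'_{m'}$ be a fresh uniform reordering of $e_1,\dots,e_{m'}$. This defines a state.

**Step 3: the energy and $\Psi$.** By Lemma 5, the expected energy of the accepted edges is
$$
\frac{P\theta}\Lambda\,\mathbb E^{\rm int}\big[\bar w_i(\tau^i(e))\,\psi(\hat\sigma(e))\big]=p\,\lambda_i[\bar w_i\psi]+o(p)\|\psi\|_\infty.
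$$
Since $\lambda_i[w_i\psi]=\bar\psi$, (5) gives the energy bound.

Next, condition additionally on $\tau^i$, and use (2), (3), Lemma 5 and (4):
$$
\mathsf D(B\mid\sigma,L,e_{\le m'})\le p\big(\lambda_i[\varphi(\bar w_i)]+\delta+o(1)\big)\le p(\Delta^*_{m'}+2\delta).
$$
Reordering edges does not increase divergence. Hence $\Psi'\le D^*_{m'}+p\Delta^*_{m'}+2\delta p\le\Psi+2\delta p$.

**Step 4: a new edge is no more predictable than $e_m$.** We claim that
$$
\mathsf D(B\mid L,Q_i,e_{Q_i})\le p\big(\mathsf D(e_m\mid\mathcal O_i)+9\delta+o(1)\big).\tag{6}
$$
The entries of $B$ are i.i.d. given $\tau^i$, $L$, $Q_i$ and the old edges. Let $(e,\omega)$ be one more such entry. Expand the left side of (6) by the chain rule. By (2), each of its $P$ terms is at most $\mathsf D((e,\omega)\mid\mathcal O_i)$. So (3) gives
$$
\mathsf D(B\mid L,Q_i,e_{Q_i})\le p\big(\mathbb E^{\rm int}\varphi(y)+\delta\big),\qquad y=\mathbb E[\bar w_i(\tau^i(e))\mid\mathcal O_i,e].\tag{7}
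$$

For $e=(v_1,\dots,v_K,\ell)$ define
$$
z(e)=\delta+\sum_{x\in A_i^K}\bar w_i(x,\ell)\prod_{s=1}^K\hat\eta^i_{v_s}(x_s)\ \in[\delta,\Gamma+1].
$$
This is a deterministic function of $\tau^{i+1}(e)$. It is also a function of $(\mathcal O_i,e)$ and the independent rounding variable $\xi$. By Lemma 7(2) and the choice of $M_i$, we have $\mathbb E^{\rm int}(y-z)^2\le4\delta^2+o(1)$.

The inequality $\log(y/z)\le y/z-1$ gives $\varphi(y)\le y\log z-z+1+(y-z)^2/z$. Therefore
$$
\begin{aligned}
\mathbb E^{\rm int}\varphi(y)&\le\mathbb E^{\rm int}\big[\bar w_i(\tau^i(e))\log z-z+1\big]+4\delta+o(1)\\
&=\lambda_{i+1}[\bar w_i\log z-z+1]+4\delta+o(1)\\
&\le\nu_{i+1}[\log z]-\lambda_{i+1}[z]+1+8\delta+o(1).
\end{aligned}
$$
The first line uses the definition of $y$, and the fact that $(\mathcal O_i,e)$ determines whether $e$ is internal. The second is Lemma 5 for $\tau^{i+1}$. In the third, (5) lets us replace $\bar w_i$ by $w_i$ at cost $\delta^2\log(1/\delta)\le\delta$. It then lets us replace $w_i\lambda_{i+1}$ by $\nu_{i+1}$ at cost $3\delta$, because $|\log z|\le2\delta^{-3}$.

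Finally, any law $\nu$ on edges and any positive function $z$ satisfy $\nu[\log z]-\lambda[z]+1\le\mathrm{KL}(\nu\|\lambda)$. Apply this to the law of $e_m$ given $(\mathcal O_i,\xi)$ and take expectations:
$$
\nu_{i+1}[\log z]-\lambda_{i+1}[z]+1\le\mathsf D(e_m\mid\mathcal O_i).
$$
Together with (7), this proves (6).

**Step 5: the batch and the pins barely help to predict $e_m$.** Put $\bar\Delta=\frac1u\sum_{j\in\mathcal J(m')}\Delta_j$. We claim that
$$
\mathsf D(e_m\mid\mathcal O_i)\le\bar\Delta+2\delta+o(1).\tag{8}
$$
Call an index in $[m']$ *unseen* if it lies outside $Q_0\cup\dots\cup Q_i$. Given the sizes of these sets, the expected number of unseen indices is at least $2u(u/cN)^{i_*}\ge2q$. The variance is at most the mean, since the indicators are negatively correlated. So with probability $1-o(1)$ there are at least $q$ unseen indices.

Condition on the value of $(Q_0,\dots,Q_i)$, which is independent of $\sigma$ and the old state. For every value, $(\ast)$ gives $\mathsf D(e_m\mid\mathcal O_i)\le1/\delta$. The values with fewer than $q$ unseen indices therefore contribute $o(1)$.

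For any other value, fix a set $Q$ of $q$ unseen indices and put $j=|Q_i|$. By $(\ast)$, the edges indexed by $Q\cup\{m\}$ are exchangeable given $\mathcal O_i$. Hence
$$
q\,\mathsf D(e_m\mid\mathcal O_i)\le\mathsf D(e_Q\mid\mathcal O_i)=\mathsf D(e_Q\mid L,e_{Q_i})+I(e_Q;\mathcal O_i\mid L,e_{Q_i}).
$$
The first term is $D_{j+q}-D_j\le q\Delta_{j+q}$. In the second, the candidates of $B$ and the pin positions are independent of the old state. Given these and $b$, the bits of $B$ and the pinned colours have entropy at most
$$
P\theta\log2+p\log|A_i|\le(\delta+o(1))q.
$$
So $\mathsf D(e_m\mid\mathcal O_i)\le\Delta_{j+q}+\delta+o(1)$ for these values. Now average over $j$. Since $q\le u$, telescoping gives
$$
\frac1u\sum_{j\in\mathcal J(m')}(\Delta_{j+q}-\Delta_j)\le\frac qu\Delta_{m'}\le\frac q{u\delta}\le\delta
$$
for large $N$. This proves (8).

**Step 6: the bound on $\Phi$.** The variables $(L,e'_{\le j})$ and $(L,e_{\le j})$ have the same law, so $D_j'=D_j+\mathsf D(B\mid L,e'_{\le j})$. Revealing the original indices of $e'_{\le j}$ can only increase the last term. Both the reordering and $Q_i$ are independent of $(L,e_{\le m'},B)$. By (6) and (8),
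$$
\frac1u\sum_{j\in\mathcal J(m')}(D'_j-D_j)\le\mathsf D(B\mid L,Q_i,e_{Q_i})\le p(\bar\Delta+12\delta).
$$
Since $D_j+p\Delta_j\le D_{j+p}$ and $\mathcal J(m')+p=\mathcal J(m)$, we obtain $\Phi'\le\Phi+12\delta p$. ∎

## 4. Proof of Theorem 1

By uniform approximation we may assume that $g$ is Lipschitz. The sequence $f_N=\mathbb EF(\mathbb G_N)/N$ is bounded. Choose $n,N\to\infty$ with $N/n\to\infty$, such that $f_n$ tends to the lower limit of this sequence and $f_N$ to its upper limit. Put $k=\lfloor N/n\rfloor$. We show that
$$
f_N\le f_n+O(\sqrt\delta)\tag{9}
$$
for small $\delta$ and large $N$ along a subsequence. In this section, implied constants depend only on the model and not on $\delta$.

**Iteration.** Start with $L=(t,b)$ and all the edges of $\mathbb G_N$. Then $\Phi=0$ and $\Psi=I(\sigma;\mathbb G_N)\le N\log|S|$. While $m-p\ge2u$, do one of the following.

- If $\Delta^*_{m-p}\le1/\delta$, apply Proposition 8.
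- Otherwise discard the last $p$ edges. This does not increase $\Phi$, and it lowers $\Psi$ by at least $p/\delta$.

There are at most $cN/p$ steps, a number bounded independently of $N$. Since $\Psi\ge0$, only $O(\delta N)$ edges are discarded. At most $3\delta N$ edges remain at the end. So the final $L$ contains $s$ batches, where $sp=cN+O(\delta N)$. Moreover,
$$
\mathsf D(L)\le\Phi=O(\delta N),\qquad I(\sigma;L)\le\Psi\le I(\sigma;\mathbb G_N)+O(\delta N).\tag{10}
$$

**The planted blocks have large free energy.** Let $G_a$ be the marked hypergraph of accepted edges on block $a$. Put $F^\sharp(L)=\sum_aF(G_a)$, with empty blocks contributing $0$. The energy bound of Proposition 8, and Lemma 5 applied to $\hat\sigma$, give
$$
\mathbb E\sum_a\mathcal H_{G_a}(\sigma)\ge\mathbb E\mathcal H_{\mathbb G_N}(\sigma)-O(\delta N).
$$
By (10), $H(\sigma\mid L)\ge H(\sigma\mid\mathbb G_N)-O(\delta N)$. The Gibbs variational principle holds with equality for $\sigma$ on $\mathbb G_N$. Applied to the blocks, it gives
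$$
\mathbb EF^\sharp\ge\mathbb E\sum_a\mathcal H_{G_a}(\sigma)+H(\sigma\mid L)\ge Nf_N-O(\delta N).\tag{11}
$$

**Removing the planting.** Work under $\mathbb P_0$, conditionally on $(t,b)$, and expose the $sP$ independent batch entries one at a time. Deleting entry $l$ changes $F^\sharp$ by at most $\|\psi\|_\infty\omega_l$. So the $l$-th martingale increment is the conditionally centred version of a variable bounded in absolute value by $\|\psi\|_\infty\omega_l$. Using $e^x\le1+x+x^2$ for $|x|\le1$, we get, for $\alpha>0$ with $\alpha\|\psi\|_\infty\le1$,
$$
\log\mathbb E_0\big[e^{\alpha(F^\sharp-\mathbb E_0[F^\sharp\mid t,b])}\,\big|\,t,b\big]\le\alpha^2\|\psi\|_\infty^2\,\mathbb E_0\Big[\sum_l\omega_l\,\Big|\,b\Big].
$$
The pair $(t,b)$ has the same law under $\mathbb P$ and $\mathbb P_0$, and $\mathbb E_0\sum_l\omega_l\le cN$. Apply the inequality $\nu[f]\le\mathrm{KL}(\nu\|\nu')+\log\nu'[e^f]$ conditionally on $(t,b)$, with $\alpha=\sqrt\delta$. By (10),
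$$
\mathbb EF^\sharp\le\mathbb E_0F^\sharp+\frac{\mathsf D(L)}\alpha+\alpha\|\psi\|_\infty^2cN=\mathbb E_0F^\sharp+O(\sqrt\delta N).\tag{12}
$$

**The null blocks.** Let $\bar F(n',m')$ be the expected value of $F$ with $n'$ vertices and $m'$ independent edges. Then
$$
|\bar F(n',m')-nf_n|=O(|n'-n|+|m'-cn|+1).
$$
Indeed, adding an edge or an isolated vertex changes $F$ by $O(1)$. Also, random edges on $[n]$ and $[n']$ can be coupled to differ with probability at most $K|n'-n|/n$.

Under $\mathbb P_0$, given its numbers $N_1$ of vertices and $m_1$ of edges, $G_1$ is distributed as this model. We have $\mathbb E|N_1-n|=o(n)$. Given $b$, the number $m_1$ is binomial with mean
$$
\frac{sP\theta}{\Lambda k}\cdot\frac{Y^K}{\mathbb EY^K}.
$$
Hence $\mathbb E_0|m_1-cn|=O(\delta n)$. It follows that $\mathbb E_0F^\sharp=k\,\mathbb E_0F(G_1)\le Nf_n+O(\delta N)$. With (11) and (12), this proves (9). As $\delta$ is arbitrary, $f_N$ converges.

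**Concentration.** We use the following consequence of Burkholder's inequality.

> **(B)** Suppose a function has $O(N)$ independent inputs, and resampling any one changes it by an amount bounded in $L^4$. Then its fourth central moment is $O(N^2)$.

Resampling an edge changes $F$ by $O(1)$, and resampling $t_v$ changes it by $O(1+\deg v)$. So (B) applies, and the Borel–Cantelli lemma completes the proof. ∎

## 5. Local Hamiltonians

Take $K=2$. Balls in $\mathbb G_N$ now carry their marks and edge orientations as well as their colours.

**Proposition 9.** *For every $r$ and every bounded Lipschitz $U$, the sequence $\frac1N\mathbb E\log\sum_\sigma\exp(NU(\mu^r_{\mathbb G_N,\sigma}))$ converges.*

*Proof.* An edge $(v_1,v_2,\ell)$ has a half-edge at each $v_j$, with *label* $(\ell,j)$. Define *views* by $y^0_v=\hat\sigma_v$ and
$$
y_v^{s+1}=\Big(y_v^0,\ \big\{(\text{label of }\iota,\ y^s_{\text{other end of }\iota}):\iota\text{ a half-edge at }v\big\}\Big).
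$$
The braces denote a set, so $y^s_v$ ranges over a finite set $\mathcal Y_s$.

If the ball $B_r(v)$ is a tree whose edges have distinct marks, then $y_v^r$ determines it as a marked coloured ball. Append to each edge mark an independent uniform symbol from a large finite set. For large $N$, this makes the expected fraction of exceptional vertices as small as we wish. The exceptional vertices do not depend on $\sigma$. So it suffices to treat
$$
\mathcal Z=\sum_\sigma\exp\big(NU(\pi(y^r))\big)
$$
with $U$ Lipschitz. We do this by storing the views in the spins and checking them with pair interactions.

Give each edge an independent uniform *identifier* in $[M]$, which is not part of its labels. An enlarged spin at $v$ consists of $\sigma_v$ and an entry $z_v(s,\chi)\in[M]\cup\{\infty\}$ for each $s<r$ and each pair $\chi$ of a label and an element of $\mathcal Y_s$. The number of entries does not depend on $M$. The *claimed views* are $\tilde y_v^0=y^0_v$ and
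$$
\tilde y_v^{s+1}=\big(y_v^0,\{\chi:z_v(s,\chi)<\infty\}\big).
$$

Consider an entry $z=z_v(s,\chi)$. Let $\mathcal I$ be the set of half-edges at $v$ whose label, paired with the value of $\tilde y^s$ at the other end, equals $\chi$. The entry is *correct* if $z$ is the least identifier in $\mathcal I$, where $\min\emptyset=\infty$. Its *penalty* is
$$
\mathbf 1\{z<\infty\}+\#\{\iota\in\mathcal I:\mathrm{id}(\iota)<z\}-\#\{\iota\in\mathcal I:\mathrm{id}(\iota)=z\}.
$$
A correct entry has penalty at most $0$. Every entry has penalty at least $\mathbf 1\{\text{incorrect}\}-c_v$, where $c_v$ counts the pairs of half-edges at $v$ with equal identifiers.

Let $\mathcal Z'$ be the partition function over enlarged spins for the Hamiltonian
$$
NU(\pi(\tilde y^r))-\sqrt M\cdot(\text{total penalty}).
$$
The total penalty is a sum of vertex terms and edge terms, so Theorem 1 applies to $\mathcal Z'$.

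Each $\sigma$ has exactly one extension with all entries correct, and its claimed views are the true ones. Hence $\mathcal Z'\ge\mathcal Z$. For a general configuration, let $V_0$ be the set of vertices with an incorrect entry. By induction on $s$, the configuration is determined by $\sigma$, $V_0$ and the entries on $V_0$. Also $\tilde y^r=y^r$ outside $\bigcup_{v\in V_0}B_r(v)$. Summing over $V_0$ gives, with $C$ independent of $M$,
$$
0\le\log\frac{\mathcal Z'}{\mathcal Z}\le C\sqrt M\sum_vc_v+\sum_v\log\Big(1+(M+1)^Ce^{C|B_r(v)|-\sqrt M}\Big).
$$
We have $\mathbb E\sum_vc_v=O(N/M+1)$ and $\mathbb E|B_r(v)|^2=O(1)$. So the expectation of the right side, divided by $N$, tends to $0$ as $N\to\infty$ and then $M\to\infty$. ∎

## 6. Proofs of Theorem 2 and the corollaries

### Proof of Theorem 2

Write $\mathfrak f(G)=\log\sum_\sigma\exp(nU(\mu^r_{G,\sigma}))$. The *edit distance* between two graphs on $[n]$ is the number of edge insertions and deletions that separate them. Models (a) and (c) have two standard properties.

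**(P1)** There is a function $\Xi$ with $\Xi(0+)=0$ such that $G_n$ is *good* with probability $1-O(n^{-2})$. Here good means that, for all $x$, every set of at most $xn$ vertices has degree sum at most $\Xi(x)n$.

In (a), this is uniform integrability of the degrees. In (c), apply (B) to $\sum_v(\deg v)^2$, with one input for each vertex: its type and the randomness of its edges to earlier vertices. Then use Cauchy–Schwarz.

**(P2)** The edit distance from $G_n$ to any nonempty set of graphs has fourth central moment $O(n^2)$.

In (c), this follows from (B). In (a), it follows from the switching martingale, which has bounded increments ([24, Theorem 2.19]; see also [22]).

An edit affects only the balls centred within distance $r$ of its endpoints. So there is $\Xi'$ with $\Xi'(0+)=0$ such that
$$
|\mathfrak f(G)-\mathfrak f(G')|\le\Xi'(x)n\quad\text{if $G$ is good and $G'$ is within $xn$ edits of $G$.}\tag{13}
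$$
Apply (P2) to the sets where $\mathfrak f$ is at most, or at least, its median. By (13), $\mathfrak f(G_n)/n$ deviates from its median by any fixed amount with probability $O(n^{-2})$. It is also bounded, so it remains to prove that its mean converges. Case (b) then follows from (a), because the probability that the configuration model is simple is bounded below [14].

By (13), it suffices to find, for each $x>0$, graphs $G_n'$ such that $\mathbb E\mathfrak f(G'_n)/n$ converges and, after relabelling vertices, $G'_n$ can be coupled within $xn+o(n)$ expected edits of $G_n$.

*Case (c).* Approximate $\kappa$ in $L^1$ by a step kernel $\kappa'$, and choose $c$ with $\kappa'\le2c$. In $\mathbb G_n$, let the vertex marks be the steps. Use the edge marks to keep each edge with probability $\kappa'/(2c)$. By Poisson approximation, the kept graph $G_n'$ can be coupled within $n\|\kappa-\kappa'\|_1+o(n)$ expected edits of $G_n$. Proposition 9 applies to $\mathfrak f(G_n')$.

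*Case (a).* Fix positive integers $D$ and $R$. Let $t_v$ have the law of $\min(d,D)$ with $d\sim\mu$. Call $(v,a)\in[n]\times[D]$ a *port* if $a\le t_v$. Take $c=R$, and edge marks uniform on $[R]\times[D]^2$.

The edge $(v,v',(j,a,a'))$ proposes, in round $j$, to pair $(v,a)$ with $(v',a')$. It is kept if these are distinct ports, both are still unpaired, and no other proposal of round $j$ involves either of them. Let $G_n'$ be the graph of kept edges. Its $r$-balls are determined by the $(r+R+1)$-balls of $\mathbb G_n$, so Proposition 9 applies to $\mathfrak f(G'_n)$.

Suppose round $j$ starts with $X$ unpaired ports and has $m_j$ proposals. Then each proposal is kept with probability
$$
\frac{X(X-1)}{(nD)^2}\Big(1-\frac2{nD}\Big)^{2(m_j-1)}.
$$
Let $x_jn$ be the expected number of unpaired ports after round $j$. Since $m_j/n\to1$ in probability, Jensen's inequality gives $x_j\le x_{j-1}-\gamma_Dx_{j-1}^2+o(1)$ for some $\gamma_D>0$. The $x_j$ decrease from at most $D$, so $x_R^2\le D/(\gamma_DR)+o(1)$.

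Given $t$, the law of the partial matching is invariant under all permutations of the ports. Completing it uniformly therefore gives the configuration model with degrees $t$, using at most $x_Rn$ expected edits.

Changing one degree by one changes the configuration model by at most two edges under a suitable coupling [22, Section 4]. After sorting both degree sequences,
$$
\mathbb E\sum_v|t_v-d_n(v)|=n\sum_{j>D}(j-D)\mu(j)+o(n).
$$
Choose $D$ large and then $R$ large. The graphs $G_n'$ depend only on $\mu$, $D$ and $R$, so the limit depends only on $\mu$. ∎

### Proof of Corollary 3

(1) Let $\mathcal Q_n$ be the set in question. For a fixed law $\nu$, take $U=-\beta\,d_{TV}(\cdot,\nu)$ with $\beta>0$. Then
$$
\big|\mathfrak f(G_n)/n+\beta\,d_{TV}(\nu,\mathcal Q_n)\big|\le\log|S|.
$$
Letting $\beta\to\infty$ shows that $d_{TV}(\nu,\mathcal Q_n)$ converges almost surely to a constant.

The laws $\mu^r_{G,\sigma}$ of good graphs form a tight family, so they lie in a fixed compact set. Almost surely, $G_n$ is eventually good, and the $1$-Lipschitz functions $d_{TV}(\cdot,\mathcal Q_n)$ converge on a countable dense subset of this compact set. They therefore converge uniformly on it, which is Hausdorff convergence.

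(2) Associate to $\sigma$ its colour frequencies and its matrix of edge counts divided by $n$. On good graphs, this pair is a uniform limit of Lipschitz functions of $\mu^1_{G,\sigma}$, obtained by ignoring roots of large degree. By (1), the set of these pairs converges. A nearly balanced colouring can be balanced by recolouring few vertices, and by (P1) this changes the matrix little. So the sets of matrices of balanced partitions converge too.

(3) For $J>0$, apply Theorem 2 with the same truncation. In general, let $\mathcal Z$ be the partition function, and let $\mathcal Z_\beta$ be obtained by replacing the zeros of $J$ by $e^{-\beta}$. Let $s_0$ index a positive row. Given $\sigma$, reset to $s_0$ all endpoints of edges with $J=0$. Summing over the reset sets gives
$$
\mathcal Z\le\mathcal Z_\beta\le\mathcal Z\prod_v\big(1+e^{-\beta/2}C^{1+\deg v}\big),
$$
where $C$ depends only on $S$, $h$ and $J$. So $\frac1n\log(\mathcal Z_\beta/\mathcal Z)\to0$ as $\beta\to\infty$, uniformly over good graphs. ∎

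### Proof of Corollary 4

Let $\mathcal Z$ be the partition function. For a vertex set $V_0$, let $\mathcal Z_{-V_0}$ be the partition function after deleting $V_0$ and the $\deg V_0$ edges that meet it. Restricting the spins of $V_0$ to $\Omega_0$ gives $\mathcal Z\ge\rho^{|V_0|+\deg V_0}\mathcal Z_{-V_0}$.

Replace $h_v$ by $h'_v$, or $J_e$ by $J'_e$, where the new potential satisfies the same assumption. By the last bound, $\log\mathcal Z$ changes by at most, respectively,
$$
\rho^{-1-2\deg v}\|h_v-h_v'\|_1\qquad\text{or}\qquad\rho^{-K-2\deg V_0}\int|J_e-J'_e|\prod_{v\in V_0}h_v ,
$$
where $V_0$ is now the vertex set of $e$. Degrees have bounded exponential moments and are independent of the potentials. In expectation, only $O(1)$ edges repeat a vertex. Replacing all the $J_e$ and then all the $h_v$ therefore changes $\frac1N\log\mathcal Z$, in $L^1$, by at most
$$
C\Big(\mathbb E\|h-h'\|_1+\mathbb E\int|J-J'|\,(\mathbb Eh)^{\otimes K}\Big)+o(1).
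$$

By separability of $L^1$, we can make this arbitrarily small with $h'$ and $J'$ of the following form, after halving $\rho$. Each takes finitely many values and is a function of the potential it replaces. These values are step functions on a common finite partition of $\Omega$. Each $J'$ is strictly positive. Each $h'$ is strictly positive on the cells of finite measure and vanishes elsewhere.

Such a model is covered by Theorem 1. The spins are the cells of finite positive measure, the marks record $h'$ and $J'$, the interaction is $\psi=\log J'$, and $g$ is linear. ∎

## 7. Additive Lipschitz parameters need not converge

Fix $\mathcal N\subset\mathbb N$. Call a connected graph *forbidden* if it has $j\in\mathcal N$ vertices and at least $5j/4$ edges. Let $\mathfrak g(G)$ be the least number of edges whose deletion leaves no forbidden subgraph. This parameter is additive over disjoint unions, and adding an edge changes it by at most $1$.

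Consider the $3$-regular configuration model, with $n$ even. For a small $a>0$ and $j\le an$, the expected number of $j$-sets spanning at least $5j/4$ edges is at most $(C(j/n)^{1/4})^j$. The sum over these $j$ tends to $0$, so with high probability there is no such set.

On this event, $\mathfrak g=0$ if $\mathcal N$ avoids $[an,n]$. If instead $\mathcal N$ contains all integers in $[an,n]$, then after the deletions every component has fewer than $5/4$ edges per vertex, so $\mathfrak g\ge n/4$. Choose $\mathcal N$ so that both cases occur for infinitely many even $n$. Then $\mathfrak g/n$ does not converge, which answers the question in [22] negatively.
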